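# Distributed Classification Needs Nearly $d^{4/3}$ Bits per Machine

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many bits $m$ machines must exchange to minimize a regularized empirical loss in dimension $d$ to inverse-polynomial accuracy. For least squares with many machines, nearly $d$ bits per machine are known to suffice at any polynomial condition number. We prove that this is impossible for classification. For every $\alpha>0$, logistic regression, the support-vector machine and linear programming require $m\,d^{4/3-\alpha}$ bits when $m$ is a large polynomial in $d$. The bound holds for all randomized interactive protocols, with unlimited rounds and unlimited local computation. It holds even when all examples are i.i.d. from one distribution. The proof encodes a sequential computation of length nearly $d^{1/3}$ in a linear system that tolerates small violations, and shows that each step costs a typical machine nearly $d$ bits.

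## 1 Introduction

Suppose that each of $m$ machines holds $n$ labeled examples, all drawn independently from one distribution. Put $N=mn$. Let $a_{i,j}\in\mathbb R^d$ be the $j$th feature vector on machine $i$, multiplied by its label $\pm1$, and assume $\|a_{i,j}\|_2\le1$. Training a linear classifier means minimizing

$$
f(w)=\frac1N\sum_{i=1}^m\sum_{j=1}^n\varphi(\langle a_{i,j},w\rangle)+\frac\lambda2\|w\|_2^2 .\tag{1}
$$

We need little from the loss.

**Assumption 1.** The function $\varphi$ is convex and nonnegative, $\varphi(t)\ge1/2$ for $t\le0$, and $\varphi(t)\le e^{-t}$ for $t\ge2$.

This covers the logistic loss, the hinge loss, and the smoothed hinge losses of Zhang and Xiao [15]. For the logistic and smoothed hinge losses, $f$ is self-concordant [15].

### 1.1 Communication cost of distributed algorithms

We use the coordinator model. A master has a private channel to each machine and decides which channel is used next. A machine's messages depend on its data, on shared randomness, and on the history of its own channel. The cost is the worst-case total number of bits on all channels, in both directions. Only the master has to produce the answer.

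The DiSCO algorithm of Zhang and Xiao [15] uses second-order information and the i.i.d. origin of the data to reduce the effect of ill-conditioning. When $\lambda\sim N^{-1/2}$, its round count does not grow polynomially with $n$. Its bound for ridge regression has no polynomial dependence on $d$, while its bound for classification has a factor $d^{1/4}$. Distributed variance reduction is also efficient in this regime [8]. All of these guarantees degrade polynomially as $\lambda$ decreases.

For least squares, the polynomial dependence on conditioning can be removed. Ghadiri et al. [5] solve it to inverse-polynomial accuracy with $\widetilde O(md+d^2)$ bits at any polynomial condition number. With many machines, this is the cost of polylogarithmically many vectors per machine. Is the same possible for classification, at least for i.i.d. data?

The known upper bounds are larger. Cutting-plane methods use $\widetilde O(md^2)$ bits for general convex problems; see [13] for two machines. An interior-point method uses $\widetilde O(md^{3/2}+d^2)$ bits for well-conditioned linear programs [5].

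At polynomial precision, the published lower bounds that we know of are of order $md+d^2$, up to logarithmic factors [1, 4, 5, 13, 14]. For large $m$ they say only that each machine must handle about one vector. The multi-round lower bounds of Arjevani and Shamir [2] restrict how the machines form their messages.

### 1.2 Outline of our approach

We show that the answer is no.

**Theorem 1.** *For every $\alpha\in(0,1/3)$ there is a constant $C$ with the following property. Let Assumption 1 hold, and let*

$$d\ge C,\qquad d^C\le m\le d^{\log d},\qquad n\ge d,\qquad 0<\lambda\le N^{-1-\alpha}.$$

*For every randomized protocol that uses at most $m\,d^{4/3-\alpha}$ bits, there is a distribution of examples such that, on i.i.d. data from it, the output $\widehat w$ satisfies $f(\widehat w)-\min f\le 1/(4N)$ with probability at most $0.01$.*

One may take $N$ and $1/\lambda$ polynomial in $d$, so the theorem does not rely on exponential precision. It concerns weak regularization, and does not conflict with the results of [8, 15] for $\lambda\sim N^{-1/2}$.

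| Problem | Lower bound | Upper bound |
|---|---|---|
| Least squares | $d$ [14] | $d$ [5] |
| Linear programming | $d^{4/3-\alpha}$ (this paper) | $d^{3/2}$ if well conditioned [5] |
| Logistic regression, hinge loss | $d^{4/3-\alpha}$, i.i.d. data (this paper) | $d^2$ (cutting planes) |

*Table 1. Bits per machine, up to logarithmic factors, when $m$ is a large polynomial in $d$ and the precision and conditioning are polynomial.*

The hard problem is a system of linear inequalities whose solution records $J$ steps of pointer chasing. Each step looks up a few secret bits. A bit is stored by correlating a Gaussian row, on a few unknown machines, with a vector known to the master. Searching for this correlation costs nearly $d$ bits per machine. Three difficulties have to be overcome.

First, every machine must hold many uninformative rows, and these rows need slack in order to be satisfied. A fractional solution can use the slack to leave the intended path. If it could do so at every step, small violations would grow exponentially. We give each step $J$ *registers*, and select one by a hierarchical Reed–Solomon code. A wrong path then seldom meets the rows that constrain the right one.

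Second, the protocol may work ahead, and one message can serve all registers at once. We therefore give each register $J$ rows and $J$ columns for each lookup. With much less than $Jd$ bits per machine, most row–column pairs remain unexamined. There are $J$ steps and $J$ registers per step, so the construction has dimension about $J^3$. This gives $J\approx d^{1/3}$ and a cost of $Jd\approx d^{4/3}$.

Third, the costs of different steps must add up, although protocols need not proceed step by step. We simulate an arbitrary protocol so that each secret bit is at all times either read or exactly uniform, and then bound the rate at which bits are read.

Several ingredients have precedents. Chains of hidden constraints go back to Nemirovski's lower bound for parallel optimization [9], and pointer chasing is classical [10]. Reduction to a single channel is in the spirit of symmetrization [11]. Lemma 4 uses the conditioning argument of direct product theorems [12]. Lemma 3 is a form of the gap-Hamming lower bound [3, 6, 7], and its proof uses the Gram–Schmidt argument of Chakrabarti and Regev [3].

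Section 2 constructs the code and Section 3 the linear system. Section 4 bounds what the channels reveal. Section 5 proves the lower bound and applies it to linear programming and classification.

## 2 Trajectories and registers

Fix $\alpha\in(0,1/3)$. Throughout, $d$ is large, $d^2\le m\le d^{\log d}$, and asymptotic notation may depend on $\alpha$. Set

$$L=\lceil400/\alpha\rceil,\qquad q=\lceil20\log_2d\rceil,\qquad c=q(L+1).$$

Let $b$ be the largest prime with $32qb^{3L}\le d$, and put $J=b^L$. Bertrand's postulate gives $J=d^{1/3-o(1)}$. Define

$$A=(4c+4)^L,\quad \eta=\frac1{12bA},\quad \tau=\log^2d,\quad B=\lceil8\tau q/\eta\rceil,\quad \varepsilon=d^{-10}.$$

Since $A$ is polylogarithmic, $B\le d^{1/L}$.

A *trajectory* is a sequence of states $x_0,\dots,x_{J-1}\in\{0,1\}^q$. Write a time $j$ in base $b$ as $j_1\cdots j_L$. A *block of depth $\ell$* consists of all times with given first $\ell$ digits. Let $j[\ell]$ be the first time in the depth-$\ell$ block containing $j$, so that $j[0]=0$ and $j[L]=j$. The *stack* at time $j$ is

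$$X_j=(x_{j[0]},\dots,x_{j[L]})\in\{0,1\}^c .$$

For $X\in\{0,1\}^c$, let $C_X$ be the polynomial over $\mathbb F_b$ whose coefficients are the bits of $X$. Two distinct such polynomials agree at fewer than $c$ points. The *register* at time $j$ is

$$\sigma_j=\big(C_{X_{j[0]}}(j_1),\dots,C_{X_{j[L-1]}}(j_L)\big)\in\mathbb F_b^L .$$

Three facts follow from the definitions.

- At time $j$, the stack $X_j$ determines every $X_{j[\ell]}$. We may therefore write $\sigma_j=\sigma(j,X_j)$.
- The stack $X_{j+1}$ is determined by $j$, $X_j$ and $x_{j+1}$.
- The first $\ell$ symbols of the register are constant on each block of depth $\ell$.

Fix unit vectors $\psi(X)\in\mathbb R^J$, for $X\in\{0,1\}^c$, whose pairwise inner products are at most $\eta$ in absolute value. Normalized random sign vectors have this property because $J\eta^2\gg c$. We also need the following hash functions, which form a list-recoverable code.

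**Lemma 1.** *There are maps $h_1,\dots,h_q:\{0,1\}^q\to[J]$ with the following property. For any sets $K_1,\dots,K_q\subset[J]$ of size at most $J/64$, at most $J$ states $x$ satisfy $h_k(x)\in K_k$ for $q/2$ or more indices $k$.*

*Proof.* Choose all values independently and uniformly. For fixed sets, a state satisfies the condition with probability at most $2^q64^{-q/2}=4^{-q}$. There are at most $2^{Jq}$ choices of sets and $2^{q(J+1)}$ choices of $J+1$ states. The union bound is $2^{Jq}2^{q(J+1)}4^{-q(J+1)}<1$. ∎

## 3 A hard system of linear inequalities

In Sections 3 and 4 and in Theorem 2, the master has an input of its own. We call the $m$ other machines *workers*.

### 3.1 The random instance

An *entry* is a tuple $e=(j,\sigma,k,\kappa)$ with $0\le j\le J-2$, $\sigma\in\mathbb F_b^L$, $k\in[q]$ and $\kappa\in[J]$. The $J$ entries with a common $(j,\sigma,k)$ form a *table*. Every entry has an independent uniform secret bit $\beta_e$.

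The *true trajectory* starts at a uniform state $x_0$ and obeys

$$x_{j+1,k}=\beta_{(j,\sigma_j,k,h_k(x_j))},\qquad k\in[q].\tag{2}$$

A *cell* is a tuple $s=(j,\sigma,k,\beta)$ with $\beta\in\{0,1\}$. There are $R\le2qJ^2$ cells. An *atom* is a pair $\omega=(s,\kappa)$ with $\kappa\in[J]$. Each entry $e$ thus has two atoms, and we call the one with $\beta\ne\beta_e$ *forbidden*.

**The columns.** Let $D\in[d/4,d/2]$ be a multiple of $B^2$, and put $p=D+2(R-1)J$. Draw a uniformly random orthonormal frame of $RJ$ vectors in $\mathbb R^p$, and split it into $p\times J$ matrices $O_s$, one per cell. Draw independent $D\times J$ matrices $\Gamma_s$ with $\mathcal N(0,1/D)$ entries, and put

$$V_s=O_s(\Gamma_s^T\Gamma_s)^{1/2}.$$

Let $V$ be the concatenation of the $V_s$. It has one column $v_\omega$ per atom. The master receives $V$ and $x_0$.

**The rows.** An *ordinary row* of cell $s$ is a standard Gaussian vector in the orthogonal complement of the columns of all other cells. For an atom $\omega$ of $s$, a row *shifted toward $\omega$* is an ordinary row plus $Bv_\omega$.

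Each worker receives $J$ independent ordinary rows for every cell, with one possible exception. Let $Q=10\log d$. Each worker independently draws at most one *mark* $(e,r)$, where $e$ is an entry and $r\in[J]$. Each possible mark has probability $Q/(mJ)$. For a worker with mark $(e,r)$, the $r$th row in the cell of the forbidden atom of $e$ is shifted toward that atom. Workers see only their rows, indexed by cell and position.

Each entry occurs in $Q$ marks on average. So with probability $1-o(1)$, every forbidden atom has a row shifted toward it.

With probability $1-o(1)$, all columns have squared norm in $[0.9,1.1]$, and distinct columns have inner products at most $d^{-1/3}$ in absolute value. Given $V$, an ordinary row of cell $s$ has inner product $\mathcal N(0,\|v_\omega\|^2)$ with each column $v_\omega$ of that cell. A union bound now shows that, with probability $1-o(1)$, every row $z$ and every atom $\omega$ of its cell satisfy

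$$
\|z\|_2\le3\sqrt d,\qquad \|v_\omega\|_2\le 2,\qquad
\langle z,v_\omega\rangle-\tau\in
\begin{cases}[B/2,\,2B]&\text{if $z$ is shifted toward $\omega$},\\ [-2\tau,\,0]&\text{otherwise.}\end{cases}\tag{3}
$$

### 3.2 The inequalities

The unknown $w$ has four parts: a number $y_\omega$ for each atom, a vector $u\in\mathbb R^p$, and, for each time $j$ and register $\sigma$, a number $M_{j,\sigma}$ and a vector $g_{j,\sigma}\in\mathbb R^J$. There are fewer than $d-1$ coordinates, and we pad to $d-1$.

A worker's row $z$ of cell $s$ stands for the inequality

$$\langle z,u\rangle\le\tau\sum_\kappa y_{(s,\kappa)}.\tag{4}$$

Any trajectory $x$ is encoded by a point $w(x)$. In this point $y_\omega=1$ on the atoms $((j,\sigma_j,k,x_{j+1,k}),h_k(x_j))$, and

$$u=Vy,\qquad M_{j,\sigma_j}=1,\qquad g_{j,\sigma_j}=\psi(X_j).$$

All other coordinates are zero.

The master's inequalities use the following linear forms. Let $M_j[\rho]$ be the sum of $M_{j,\sigma}$ over the registers that begin with the string $\rho$. Let $X$ be a stack that can occur at time $j$, let $\sigma=\sigma(j,X)$, and let $\sigma^\ell$ consist of the first $\ell$ symbols of $\sigma$. Define

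$$t_j(X)=\langle\psi(X),g_{j,\sigma}\rangle,\qquad I_j^\ell(X)=M_j[\sigma^\ell]-t_j(X),\qquad I_j(X)=I_j^L(X).$$

For a mixture of trajectories, $t_j(X)$ approximates the mass with stack $X$, and $I_j(X)$ approximates the remaining mass in the same register.

Let $x$ be the last state in $X$, and let $x'$ be any next state. Consider the $q$ cells $(j,\sigma,k,1-x'_k)$. Let $F_j(X,x')$ be the sum of $y$ over the atoms with $\kappa=h_k(x)$ in these cells. Let $G_j(X,x')$ be the sum over their other atoms.

The master holds the following constraints, for all times and all stacks that can occur at those times.

**(C1)** $y\ge0$, $\ u=Vy$, $\ \|w\|_\infty\le d$, $\ \sum_\sigma M_{0,\sigma}\le1$, and $t_0(X_0)\ge1$, where $X_0$ is the true initial stack.

**(C2)** $I_j(X)\ge0$, and $t_j(X)+t_j(\widetilde X)\le3/2$ whenever $X\ne\widetilde X$.

**(C3)** $G_j(X,x')\le2q\,I_j(X)$ for every $x'$.

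**(C4)** If $X'$ is the stack at time $j+1$ obtained from $X$ and $x'$, then

$$t_{j+1}(X')\ge t_j(X)-F_j(X,x')-2\eta\big(I_j(X)+I_{j+1}(X')\big).$$

**(C5)** If $j$ starts a block of depth $\ell<L$, then

$$\sum_{i=0}^{b-1}M_{j+ib^{L-\ell-1}}\big[\sigma^\ell,C_X(i)\big]\le b\,t_j(X)+(2c+2)\,I_j^\ell(X).$$

There are $d^{O(L)}$ of these constraints. None depends on the secret bits.

### 3.3 Approximate solutions reveal the trajectory

Call $w$ *$\varepsilon$-feasible* if it violates no scalar constraint by more than $\varepsilon$.

**Lemma 2.** *Consider (C1)–(C5), together with (4) for any collection of rows satisfying (3).*

*(a) The encoding of the true trajectory is feasible.*

*(b) Suppose that the collection contains a row shifted toward every forbidden atom. Then at every $\varepsilon$-feasible point, the true stack $X_{J-1}$ is the only stack $X$ with $t_{J-1}(X)\ge0.9$.*

*Proof.* (a) A row of cell $s$ is orthogonal to the columns of the other cells. When $u=Vy$, inequality (4) therefore reads

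$$\sum_\kappa\big(\langle z,v_{(s,\kappa)}\rangle-\tau\big)\,y_{(s,\kappa)}\le0.\tag{5}$$

The true trajectory uses no forbidden atom, so (5) follows from (3). Constraint (C1) is immediate.

For a stack $X$ at time $j$ there are three cases.

- If $X=X_j$, then $t_j(X)=1$ and $I_j(X)=0$.
- If $\sigma(j,X)\ne\sigma_j$, then both forms vanish.
- Otherwise $|t_j(X)|\le\eta$ and $I_j(X)\ge1/2$.

This gives (C2). It also gives (C3), because $G_j\le q$ and $G_j$ can be nonzero only in the third case.

The three cases show that $t_j(X)\ge-2\eta I_j(X)$ always, and that $t_j(X)\le2\eta I_j(X)$ when $X\ne X_j$. This proves (C4) for $X\ne X_j$. If $X=X_j$ and $x'=x_{j+1}$, then $t_{j+1}(X')=1$. If $X=X_j$ and $x'\ne x_{j+1}$, then $F_j(X,x')\ge1$. In both cases (C4) holds.

In (C5), both sides vanish if $\sigma^\ell$ is not a prefix of $\sigma_j$, and both equal $b$ if $X=X_j$. In the remaining case, the left side counts the agreements of $C_X$ and $C_{X_j}$, so it is less than $c$. The right side is at least $-b\eta+(c+1)\ge c$.

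(b) Evaluate all forms at the true stacks and states, and drop their arguments. By (2), the atoms in $F_j$ are forbidden. Apply (5), which now holds up to $O(d\varepsilon)$, to the $q$ rows shifted toward them. Using (3), $y\ge-\varepsilon$, (C2) and (C3), we get

$$F_j\le\frac{4\tau}B\,G_j+O(d\varepsilon)\le\eta I_j+O(d\varepsilon).$$

Then (C4) gives $t_{j+1}\ge t_j-3\eta(I_j+I_{j+1})-O(d\varepsilon)$.

For a block $\mathcal B$ starting at $j$, put $\Sigma(\mathcal B)=\sum_{j'\in\mathcal B}I_{j'}$. Since every $I_{j'}\ge-\varepsilon$, summation gives

$$t_{j'}\ge t_j-6\eta\,\Sigma(\mathcal B)-O(d^2\varepsilon)\qquad(j'\in\mathcal B).\tag{6}$$

Let $A_\ell=(4c+4)^{L-\ell}$. We prove by downward induction that every depth-$\ell$ block $\mathcal B$ starting at $j$ satisfies

$$\Sigma(\mathcal B)\le A_\ell I_j^\ell+\epsilon_\ell,\tag{7}$$

where $\epsilon_L=0$ and $\epsilon_\ell=2b\epsilon_{\ell+1}+O(bAd^2\varepsilon)$. For $\ell=L$ this is an identity.

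For $\ell<L$, let $j^{(0)},\dots,j^{(b-1)}$ be the first times of the sub-blocks. The left side of (C5) equals $\sum_i(I^{\ell+1}_{j^{(i)}}+t_{j^{(i)}})$. So (C5) and (6) imply

$$\sum_iI^{\ell+1}_{j^{(i)}}\le(2c+2)I_j^\ell+6b\eta\,\Sigma(\mathcal B)+O(bd^2\varepsilon).$$

Sum the induction hypothesis over the sub-blocks and insert this bound. The coefficient of $\Sigma(\mathcal B)$ on the right is $6b\eta A_{\ell+1}\le1/2$, and $\Sigma(\mathcal B)\ge-J\varepsilon$. Rearranging proves (7).

At depth zero, (C1) gives $I_0^0\le2\varepsilon$. Also $\epsilon_0=O((2b)^LAd^2\varepsilon)=O(d^3\varepsilon)$. By (7) and (6), $t_{J-1}\ge1-O(d^3\varepsilon)\ge0.9$. Uniqueness follows from (C2). ∎

## 4 Information analysis

Fix the coins of a protocol, so that it is deterministic. We may assume that it consists of *exchanges*, in each of which the master sends one bit to a worker and receives one bit back. Set

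$$\theta=\frac1{1000Q},\qquad S=\lfloor d^{1-\alpha/2}\rfloor,\qquad T_j=j\lfloor\theta mS\rfloor .$$

For large $d$ we have $T_{J-1}\ge md^{4/3-\alpha}$. Assume that the protocol stops after at most $T_{J-1}$ exchanges, whatever the replies are. Let $H$ be its full transcript. Let $\Omega$ consist of $V$, $x_0$, the secret bits and the marks. Given $\Omega$, the workers' inputs are independent.

### 4.1 Two tools

The first tool says that detecting one shifted row requires nearly $D$ bits of information. We write $\mathrm{KL}(z\mid\Pi\,\|\,\gamma)$ for the expected relative entropy, with respect to $\gamma$, of the law of $z$ given $\Pi$. The proof is in Appendix A.

**Lemma 3.** *Alice holds $z\in\mathbb R^D$, and Bob holds $v\in\mathbb R^D$ with an arbitrary law. They run a private-coin protocol whose transcript $\Pi$ has length at most $T$, where $T\ge1$. Suppose that, when $z\sim\mathcal N(0,I)$ is independent of $v$,*

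$$\mathrm{KL}\big(z\mid\Pi\,\|\,\mathcal N(0,I)\big)+\mathrm{KL}\big(v\mid\Pi\,\|\,\mathcal N(0,I/D)\big)+\log(T+2)\le\delta D .$$

*Then replacing $z$ by $z+Bv$ changes the law of $\Pi$ by $O(B^4\delta^{1/24})$ in total variation.*

The second tool turns expectation bounds for one worker into high-probability bounds for the average worker. A *null experiment for worker $i$* is an execution of the following kind.

- The variable $\Omega$ has density at most $d^5$ with respect to its original law.
- Worker $i$ receives only ordinary rows, freshly drawn given $V$.
- Each reply of another worker is drawn from an arbitrary law depending on $\Omega$ and the transcript so far.

Let $\mathcal T$ be the event that at most $\theta^3m/2$ workers are marked. At most $dQ$ workers are marked on average, so $\mathbb P(\mathcal T)=1-o(1)$.

**Lemma 4.** *Let $Y_1,\dots,Y_m\in[0,1]$ be functions of $(V,H)$. Suppose that, for every $i$, $\mathbb EY_i\le\bar y$ in all null experiments for worker $i$. Then the event*

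$$\mathcal A=\mathcal T\cap\Big\{\frac1m\sum_iY_i>\bar y+\theta^3\Big\}$$

*has probability less than $d^{-5}$ in the actual execution.*

*Proof.* Suppose not, and let $P_{\mathcal A}$ be the law of $(\Omega,H)$ given $\mathcal A$. Its relative entropy from the original law is at most $5\log d$. Expand this by the chain rule, first over $\Omega$ and then over the replies in order. Let $K_i$ be the total contribution of the replies of worker $i$. Then $\sum_iK_i\le5\log d$.

Define $P_i$ by generating $\Omega$ and the replies of the other workers from their successive conditional laws under $P_{\mathcal A}$, while worker $i$ runs on ordinary rows. Conditional laws at histories of probability zero are chosen arbitrarily. This is a null experiment.

For values of $\Omega$ in which worker $i$ is unmarked, its reply law under $P_i$ is its original reply law. Pinsker's inequality therefore gives

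$$\mathrm{TV}(P_{\mathcal A},P_i)\le P_{\mathcal A}(i\text{ is marked})+\sqrt{K_i/2}.$$

The average of the right side over $i$ is at most $\theta^3/2+\sqrt{5\log d/(2m)}<\theta^3$. Hence $\frac1m\sum_iY_i$ has mean below $\bar y+\theta^3$ under $P_{\mathcal A}$. This contradicts the definition of $\mathcal A$. ∎

### 4.2 Tested and exposed positions

Fix $V$, and let $\pi$ be a transcript of the channel to worker $i$. Let $\nu_i(\pi)$ be the probability that this worker, holding only ordinary rows, gives the replies in $\pi$ when sent the master's bits in $\pi$. Let $\nu_i^{\omega,r}(\pi)$ be the same probability when row $r$ of the cell of $\omega$ is shifted toward $\omega$.

We call $(i,\omega,r)$ a *position*.

- The position is *tested* by $\pi$ if some prefix $\pi'$ satisfies $\nu_i^{\omega,r}(\pi')<(1-\theta)\nu_i(\pi')$.
- Its *risk* at $\pi$ is the largest probability that it is tested after at most $S$ further exchanges on this channel. The maximum is over all strategies of the master, with replies drawn from $\nu_i$ conditioned on $\pi$.
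- It is *exposed* by $\pi$ if its risk exceeds $\theta$ at some prefix of $\pi$.

A tested position is exposed. All three notions depend only on $V$ and $\pi$, so the master can evaluate them.

**Lemma 5.** *With probability $1-o(1)$, the event $\mathcal T$ and the following statements hold.*

*(a) In every cell, at most a $\theta^2$ fraction of the $mJ^2$ positions is ever exposed.*

*(b) For every $j$ and every atom $\omega$, at most a $2\theta$ fraction of the positions $(i,\omega,r)$ is unexposed at time $T_j$ and becomes tested within the next $S$ exchanges on channel $i$.*

*Proof.* For (b), let $Y_i$ be the fraction of $r\in[J]$ for which the stated event occurs. In a null experiment, condition on $\Omega$ and the history up to $T_j$. The master's later messages to worker $i$ then form a randomized strategy, so $\mathbb EY_i\le\theta$ by the definition of risk. Apply Lemma 4 and a union bound over at most $d^2$ pairs $(j,\omega)$.

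For (a), fix a cell $s$ and put $U=\lceil JS/\theta^2\rceil$. At most $\theta^3m$ channels carry more than $U$ exchanges. Let $Y_i$ be the fraction of the positions of worker $i$ in cell $s$ that are exposed within its first $U$ exchanges. By Lemma 4 and a union bound over cells, it suffices to show that $\mathbb EY_i\le\theta^3$ in every null experiment for worker $i$.

*Reduction to independent inputs.* Let $\mathcal C$ consist of the columns of all other cells and the rows of worker $i$ in those cells. The orthogonal complement $\mathcal H$ of these vectors has dimension $p-2(R-1)J=D$ almost surely, and it contains the columns of $V_s$.

First suppose that $V$ has its original law. The construction is rotation invariant, and $\Gamma_s$ is independent of $(O_s,\mathcal C)$. Given $\mathcal C$, the frame $O_s$ is therefore uniform in $\mathcal H$, and the columns of $V_s$ are independent $\mathcal N(0,I_{\mathcal H}/D)$ vectors. In a null experiment, the expected relative entropy of $V_s$ given $\mathcal C$ from this product law is thus at most $5\log d$.

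The law of the rows of worker $i$ in cell $s$ depends only on the columns of the other cells. Given $\mathcal C$, these rows are therefore independent of $\Omega$. Their projections $z_1,\dots,z_J$ onto $\mathcal H$ are independent standard Gaussians.

Let $\Pi_0$ be the first $U$ exchanges on channel $i$, or all of them if there are fewer. Its entropy is $O(U)$. Relative entropy from a product measure is at least the sum of the relative entropies of the marginals. Hence

$$\sum_r\mathrm{KL}\big(z_r\mid\Pi_0,\mathcal C\,\|\,\mathcal N(0,I_{\mathcal H})\big)+\sum_\kappa\mathrm{KL}\big(v_{(s,\kappa)}\mid\Pi_0,\mathcal C\,\|\,\mathcal N(0,I_{\mathcal H}/D)\big)=O(U).\tag{8}$$

*A test for one position.* Fix $\mathcal C$, an atom $\omega$ of cell $s$, and $r$. Alice plays worker $i$ with input $z_r$. Bob plays everything else with input $v_\omega$. Each draws the rest of their data privately, from its conditional law.

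They run the null experiment until $(i,\omega,r)$ is exposed, or the channel has carried $U$ exchanges, or the protocol ends. If the position is exposed, Bob follows a strategy that attains its risk. Finally, he announces whether the position is tested. We add a continue/stop bit before each exchange.

This transcript is determined by $\Pi_0$ and $O(S+\log d)$ additional bits. By (8), Lemma 3 applies with a value of $\delta$ whose average over $(\mathcal C,\omega,r)$ is

$$O\Big(\frac{U/J+S+\log d}{D}\Big)=d^{-\alpha/2+o(1)}.$$

Let $P_{\rm exp}$ be the probability that the position is exposed within $U$ exchanges. Without a shift, Bob announces "tested" with probability at least $\theta P_{\rm exp}$.

With the shift, the probability of this announcement is at most $1-\theta$ times as large. To see this, condition on Bob's data and coins, and sum the inequality $\nu_i^{\omega,r}<(1-\theta)\nu_i$ over the minimal prefixes that test the position.

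The total variation distance is therefore at least $\theta^2P_{\rm exp}$. Averaging and using Jensen's inequality, we obtain

$$\mathbb EY_i\le\theta^{-2}B^4d^{-\alpha/48+o(1)}\le d^{\alpha/100-\alpha/48+o(1)}\le\theta^3 .\qquad∎$$

## 5 The lower bound

**Theorem 2.** *On the random instance of Section 3, a protocol that uses at most $md^{4/3-\alpha}$ bits identifies $x_{J-1}$ with probability $o(1)$. Consequently, it outputs an $\varepsilon$-feasible point with probability $o(1)$, although the system is feasible with probability $1-o(1)$.*

*Proof.* By Lemma 2, only the first assertion needs proof.

**Step 1: a simulation that reads few secret bits.** Fix $V$. We generate the replies without generating the rows. Every worker is either *alive* or *dead*.

An unmarked worker is always alive and replies according to $\nu_i$. Consider a worker with mark $(e,r)$, and let $\omega$ be the forbidden atom of $e$. Put $\chi(\pi)=0$ if $\pi$ tests $(i,\omega',r)$ for either of the two atoms $\omega'$ of $e$. Otherwise put $\chi(\pi)=1-\theta$. By the definition of testing,

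$$\mu(\pi):=\nu_i^{\omega,r}(\pi)-\chi(\pi)\nu_i(\pi)\ge0 .$$

The marked worker behaves as follows.

1. It dies with probability $\theta$ before the protocol starts.
2. While alive, it draws a tentative reply from $\nu_i$, conditioned on its channel history. If the extended transcript has $\chi>0$, it sends that reply. Otherwise it dies.
3. A dead worker, including one that has just died, chooses between the two extensions $\pi'$ of its transcript with probabilities proportional to $\mu(\pi')$.

We claim that, for fixed messages from the master, the worker produces $\pi$ and is alive with probability $\chi(\pi)\nu_i(\pi)$, and produces $\pi$ and is dead with probability $\mu(\pi)$. This holds for the empty transcript. Suppose it holds at $\pi$. Rule 2 gives the alive probabilities at both extensions. The remaining probability is

$$\nu_i^{\omega,r}(\pi)-\sum_{\pi'}\chi(\pi')\nu_i(\pi')=\sum_{\pi'}\mu(\pi'),$$

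and rule 3 divides it correctly. The simulation therefore reproduces the law of $(\Omega,H)$, and Lemma 5 applies to it.

The function $\chi$ does not depend on $\beta_e$. So the simulation needs to *read* $\beta_e$ only when a worker whose mark contains $e$ dies. For the analysis, we also read $x_j$ at time $T_j$, which for $j\ge1$ means reading its $q$ secret bits.

Let the *history* consist of $V$, the transcript, the tentative replies, the identities and marks of dead workers, and everything read so far. Given the history, the unread secret bits are independent and uniform.

**Step 2: a bound on deaths.** Given the history, an alive worker has any particular mark with probability at most $2Q/(mJ)$. Indeed, it was unmarked with prior probability at least $1/2$, and conditioning on its survival only removes weight from the marks.

Fix a set $\mathcal E$ of entries at the start of some period. Let $Z$ count the deaths in this period of workers whose mark has its entry in $\mathcal E$. Define a charge $\Phi$ as follows. Add $2Q/(mJ)$ whenever a tentative reply of an alive worker first tests a pair $(e,r)$ with $e\in\mathcal E$, meaning that it tests one of the two corresponding positions. If the period includes the initial deaths, also add $\theta Q|\mathcal E|/m$ for each worker.

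At each step, the added charge bounds the conditional probability of a counted death. Since $1+(\mathrm e-1)h\le\mathrm e^{2h}$, the process $\exp(Z-2\Phi)$ is a supermartingale. Thus

$$\mathbb P(Z\ge z,\ \Phi\le\phi)\le \mathrm e^{-z+2\phi}.\tag{9}$$

A tentative reply can differ from the actual reply only at a marked worker. On $\mathcal T$, marked workers contribute at most $\theta^3mJ$ charged pairs $(i,r)$ for each entry.

**Step 3: most entries stay fresh.** Call an entry *fresh* if it is unread and, for each of its atoms $\omega$, at most a $\theta$ fraction of the positions $(i,\omega,r)$ is exposed.

Apply (9) to one table over the whole execution. On the event of Lemma 5,

$$\Phi\le\theta QJ+2QJ(2\theta^2+\theta^3)\le J/500 .$$

The probability that this event holds and deaths cause more than $J/128$ entries of the table to be read is $\mathrm e^{-\Omega(J)}$. By Lemma 5(a), at most $2\theta J\le J/128$ entries of a table fail the exposure condition.

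A union bound over tables gives the following with probability $1-o(1)$: for every $j$, each table of step $j$ has at most $J/64$ entries that are not fresh at time $T_j$.

**Step 4: the next state remains uncertain.** Let $\mathcal U_j$ be the event that at least $q/4$ bits of $x_j$ are unread at time $T_j$, just before we read $x_j$. The event $\mathcal U_0$ always holds, because $x_0$ plays no part in the initial deaths.

Call a state $x$ *bad for step $j$* if, for some register $\sigma$, at least $q/2$ of the entries $(j,\sigma,k,h_k(x))$ are not fresh at time $T_j$. The set of bad states is determined before $x_j$ is read. By Step 3 and Lemma 1, with probability $1-o(1)$ it has at most $J^2$ elements for every $j$. For any history in which this size bound and $\mathcal U_j$ hold, $x_j$ is bad with probability at most

$$J^22^{-q/4}\le d^{-4}.$$

Suppose that $x_j$ is not bad. Let $\mathcal E$ be the set of fresh entries among the $q$ entries in (2). Then $|\mathcal E|>q/2$.

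Fix an atom of one of these entries. Each of its positions that is tested by time $T_{j+1}$ is of one of three kinds.

- It was exposed at time $T_j$. These form at most a $\theta$ fraction.
- Its channel carries more than $S$ exchanges between $T_j$ and $T_{j+1}$. These form at most a $\theta$ fraction.
- It is counted in Lemma 5(b). These form at most a $2\theta$ fraction.

Including both atoms and the marked workers, the charge for $\mathcal E$ in this period is at most

$$q\cdot2Q\cdot(8\theta+\theta^3)\le0.018q .$$

By (9), the probability that this bound holds and $q/4$ or more entries of $\mathcal E$ are read is at most $\mathrm e^{-q/5}\le d^{-5}$. If fewer are read, $\mathcal U_{j+1}$ holds.

Sum these failure probabilities over $j<J$, and add the failure probabilities of Lemma 5 and Step 3 once. This shows that $\mathbb P(\mathcal U_{J-1})=1-o(1)$. The master's output is determined by the history before $x_{J-1}$ is read. On $\mathcal U_{J-1}$, it identifies $x_{J-1}$ with conditional probability at most $2^{-q/4}$. ∎

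The exponent cannot be improved on this instance. The master can follow the true trajectory by sending $O(q)$ rounded columns to every worker at each step, for a total of $\widetilde O(mJd)=\widetilde O(md^{4/3})$ bits.

### 5.1 Application to linear programming

**Corollary 1.** *Let $\alpha\in(0,1/3)$, let $d$ be sufficiently large, and let $d^2\le m\le d^{\log d}$. Finding a feasible point of a linear program with at most $d$ variables, whose constraints are divided among a master and $m$ workers, requires $md^{4/3-\alpha}$ bits for success probability $2/3$. This holds even when the master has $d^{O(1/\alpha)}$ constraints, each worker has at most $d$, all coefficients have $O(\log d)$ bits, and the feasible set contains a ball of radius $d^{-12}$ and lies in a ball of radius $2d^2$.*

*Proof.* Relax each constraint of Section 3 by $\varepsilon/2$, and let its holder round the coefficients to precision $d^{-14}$. Under (3), all constraint normals have norm at most $d$. By the box constraint in (C1), rounding changes the value of a constraint by $o(\varepsilon)$.

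The new feasible set therefore contains the ball of radius $d^{-12}$ around the encoded true trajectory. All of its points are $\varepsilon$-feasible for the original system. Apply Theorem 2. ∎

### 5.2 Application to binary classification

*Proof of Theorem 1.* Turn each constraint $\langle a,w\rangle\le\beta$ into the example

$$\frac{(-a,\ \beta+\varepsilon)}{\max\{2d,\ \|(-a,\beta+\varepsilon)\|_2\}}\in\mathbb R^d .$$

Let $N_0=d^{O(L)}$ be the number of the master's constraints, counting an equation as two inequalities. Choose $C$ so that $m\ge d^3N_0$ and $N^\alpha\ge4d^{26}\log^2(16N)$.

**The distribution.** Given $V$, $x_0$ and the secret bits, draw an example from the following mixture.

- Each of the master's constraints has probability $(\log^2d)/N$.
- Each cell $s$ has probability $J/(4n)$. In this case draw a row of cell $s$ and use (4). For each forbidden atom of $s$, the row is shifted toward it with probability $Q/(mJ)$. Otherwise the row is ordinary.
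- The remaining probability, which is at least $1/2$, goes to $(0,\dots,0,1)$.

Among $N$ independent examples, each forbidden atom has $Q/4=2.5\log d$ shifted rows on average. So with probability $1-o(1)$, the sample contains all of the master's constraints, the vector $(0,\dots,0,1)$, and a shifted row for every forbidden atom. With probability $1-o(1)$ it also satisfies (3), because the expected number of rows is at most $md$.

**An accurate minimizer reveals $x_{J-1}$.** Let $x$ be the true trajectory. By Lemma 2(a), the unit vector in the direction of $(w(x),1)$ has inner product at least $\varepsilon/(4d^2)\ge d^{-13}$ with every example. Multiply it by $d^{13}\log(16N)$. Assumption 1 gives

$$\min f\le\frac1{16N}+\frac\lambda2\,d^{26}\log^2(16N)\le\frac3{16N}.$$

Hence $f(\widehat w)-\min f\le1/(4N)$ implies $f(\widehat w)<1/(2N)$.

A single example with nonpositive inner product would contribute at least $1/(2N)$ to $f$. So $\widehat w$ has positive inner product with every example, and in particular its last coordinate is positive. Dividing by that coordinate gives an $\varepsilon$-feasible point for the sampled constraints. By Lemma 2(b), this point determines $x_{J-1}$.

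**Simulating the sample.** Start from the instance of Section 3. Use shared randomness to choose, for each of the $N$ examples, which master constraint, which cell, or the last vector it represents. Worker $i$ supplies its examples from cell $s$ by using its rows of that cell in order. If a machine needs one of the master's constraints, the master simulates that whole machine, drawing fresh ordinary rows for it. This setup uses no communication.

The result differs from an i.i.d. sample for three reasons.

1. A worker may need more than $J$ rows of one cell. This has probability at most $md(\mathrm e/4)^J=o(1)$.
2. A worker in Section 3 has at most one shifted row, whereas shifts in the i.i.d. sample are independent. The individual shift probabilities agree, and they sum to at most $dQ/m$ per worker. The total variation distance over all workers is $O(m(dQ/m)^2)=o(1)$.
3. A machine simulated by the master may correspond to a marked worker. This has probability at most $N_0(\log^2d)\,dQ/m=o(1)$.

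If the master is itself one of the $m$ machines, it simulates that machine in the same way.

A protocol for (1) therefore yields a protocol for identifying $x_{J-1}$, with the same cost and a loss of $o(1)$ in success probability. By Theorem 2, its success probability, averaged over $V$, $x_0$ and the secret bits, is $o(1)$. Some choice of these parameters gives the distribution claimed in the theorem. ∎

## 6 Conclusions

With many machines and polynomial conditioning, least squares costs nearly $d$ bits per machine. Logistic regression, the support-vector machine and linear programming cost at least $d^{4/3-\alpha}$. The separation holds for self-concordant objectives and i.i.d. data, and it does not depend on how messages are formed. In particular, no preconditioning or compression scheme can solve weakly regularized classification with polylogarithmically many vectors per machine.

We have not determined the optimal exponent. The upper bounds in Table 1 are larger, and a stronger lower bound would need a different instance. Our result also counts a broadcast once for each recipient, and it concerns the optimization of (1). It does not address free broadcast, or prediction with classifiers that need not be linear.

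## Appendix A. Proof of Lemma 3

We first treat a shift of constant size. The Gram–Schmidt step follows [3].

**Lemma 6.** *Let $\xi\sim\mathcal N(0,I_k)$ be independent of $\zeta\in\mathbb R^k$. Suppose that $\xi$ and $\zeta$ are also independent given a random variable $W$, and that*

$$\mathrm{KL}\big(\xi\mid W\,\|\,\mathcal N(0,I)\big)+\mathrm{KL}\big(\zeta\mid W\,\|\,\mathcal N(0,I/k)\big)+1\le\vartheta k .$$

*Then reweighting the probability measure by $E=\exp(\langle\xi,\zeta\rangle-\|\zeta\|^2/2)$ changes the law of $W$ by $O(\vartheta^{1/12})$ in total variation.*

*Proof.* We may assume that $\vartheta$ is small, and hence that $k$ is large. Put $k_0=\lceil\vartheta^{1/3}k\rceil$.

Given $W$, draw independent copies $\zeta_1,\dots,\zeta_{k_0}$ of $\zeta$, independently of $\xi$. Let $\iota$ be uniform in $[k_0]$. The triple $(\xi,\zeta_\iota,W)$ has the law of $(\xi,\zeta,W)$, so we identify $\zeta$ with $\zeta_\iota$.

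Apply Gram–Schmidt to the copies, and let $Y_1,\dots,Y_{k_0}$ be the coordinates of $\xi$ along the resulting vectors. Let $\mathcal G$ be generated by $W$, the copies, $\iota$, and $Y_1,\dots,Y_{\iota-1}$. By the chain rule,

$$\mathrm{KL}\big(Y_\iota\mid\mathcal G\,\|\,\mathcal N(0,1)\big)\le\vartheta k/k_0\le\vartheta^{2/3}.\tag{10}$$

Let $P$ be the projection onto the span of $\zeta_1,\dots,\zeta_{\iota-1}$. Then

$$X:=\frac{\langle\xi,\zeta\rangle}{\|\zeta\|}=\rho Y_\iota+\mu,\qquad \rho=\Big(1-\frac{\|P\zeta\|^2}{\|\zeta\|^2}\Big)^{1/2},$$

where $\rho$ and $\mu$ are $\mathcal G$-measurable.

For a fixed $P$ of rank at most $k_0$, the mean of $\exp(k\|P\zeta\|^2/4)$ under $\mathcal N(0,I/k)$ is at most $2^{k_0/2}$. Given $W$, the vector $\zeta$ is independent of $P$. The variational formula for relative entropy therefore gives

$$\mathbb E\|P\zeta\|^2\le4\vartheta+2k_0/k=O(\vartheta^{1/3}).$$

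The event $\|\zeta\|\notin[1/2,2]$ has probability $\mathrm e^{-\Omega(k)}$ under $\mathcal N(0,I/k)$, so its actual probability is $O(\vartheta)$. It follows that $\mathbb E(1-\rho)=O(\vartheta^{1/3})$. By (10) and Pinsker's inequality, the law of $X$ given $\mathcal G$ is within $O(\vartheta^{1/3})$ of $\mathcal N(\mu,1)$ in expected total variation.

Unconditionally, $X$ is standard normal. The function $\mathrm e^{-x^2/2}$ has mean $\mathrm e^{-\mu^2/4}/\sqrt2$ under $\mathcal N(\mu,1)$. Comparing means gives $\mathbb E(1-\mathrm e^{-\mu^2/4})=O(\vartheta^{1/3})$, and hence $\mathbb E\min\{1,|\mu|\}=O(\vartheta^{1/6})$.

Let $\Delta$ be the total variation distance between the law of $X$ given $\mathcal G$ and $\mathcal N(0,1)$. We have shown that $\mathbb E\Delta=O(\vartheta^{1/6})$.

Now $E=\exp(\|\zeta\|X-\|\zeta\|^2/2)$. When $\|\zeta\|\le2$, this function of a standard normal variable has mean one and second moment at most $\mathrm e^4$. The Cauchy–Schwarz inequality then gives $\mathbb E[E\mid\mathcal G]\ge1-\mathrm e^2\sqrt\Delta$. Since $\mathbb EE=1$, the distance in the lemma equals

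$$\mathbb E\big(1-\mathbb E[E\mid W]\big)_+\le\mathbb E\big(1-\mathbb E[E\mid\mathcal G]\big)_+=O(\vartheta^{1/12}).\qquad∎$$

*Proof of Lemma 3.* Assume $\delta\le1$, and put $s=\sqrt\delta\,D$, so that $s\ge\delta D\ge1$. Let $P_0$ be the law with independent inputs.

*Truncation.* For a prefix $\pi$, the rectangle property gives

$$\mathbb P(\pi\mid z,v)=P_0(\pi)f_\pi(z)g_\pi(v),$$

where $f_\pi$ and $g_\pi$ are the densities of the posterior laws of $z$ and $v$ with respect to their priors. Only Alice's bits change $f_\pi$, and only Bob's bits change $g_\pi$.

Modify the protocol so that a player aborts instead of sending a bit that would raise their own density above $\mathrm e^s$. Call the new transcript $\Pi'$.

In the original protocol, $1/f_\pi(z)$ is a nonnegative supermartingale along the transcript under $P_0$. If $f_\pi(z)$ ever exceeds $\mathrm e^s$, its final value therefore exceeds $\mathrm e^s/2$ with conditional probability at least $1/2$. Also

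$$\mathbb E(\log f_\Pi(z))_+\le I(z;\Pi)+1\le2\delta D .$$

The same statements hold for Bob. By Markov's inequality, the abort probability under $P_0$ is $O(\sqrt\delta)$.

For every input, an outcome that ends at the prefix $\pi$ has probability at most $\mathrm e^{2s}P_0(\pi)$. The sum of $P_0(\pi)$ over all prefixes is at most $T+1$. Hence, under any input law that is absolutely continuous with respect to the independent one,

$$I(z,v;\Pi')\le2s+\log(T+1)\le3s.\tag{11}$$

*Hybrids.* Split the coordinates into $B^2$ groups of size $k=D/B^2$. Let $P_h$ be the law in which $Bv$ is added to $z$ on the first $h$ groups.

To compare $P_h$ with $P_{h+1}$, let $\xi$ and $\zeta$ be the restrictions of $z$ and $Bv$ to group $h+1$. Let $W$ consist of $\Pi'$ and the first $h$ groups of both inputs.

Under $P_h$, the vector $\xi$ is standard normal and independent of $\zeta$. Given the first $h$ groups, the remaining parts of $z$ and $v$ are independent. By the rectangle property, they stay independent given $W$.

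The hypothesis implies that the law of $v$ has relative entropy at most $\delta D$ from $\mathcal N(0,I/D)$. By this fact, (11) and the chain rule, the two relative entropies in Lemma 6 are at most $3s$ and $3s+\delta D$. Lemma 6 thus applies with $\vartheta=8B^2\sqrt\delta$, and reweighting by $E$ turns $P_h$ into $P_{h+1}$.

Summing over $h$ shows that the full shift changes the law of $\Pi'$ by

$$O\big(B^2(B^2\sqrt\delta)^{1/12}\big)=O(B^4\delta^{1/24}).$$

The abort probability after the shift is therefore also $O(B^4\delta^{1/24})$. The transcripts $\Pi$ and $\Pi'$ agree unless there is an abort, which proves the lemma. ∎

## References

[1] D. Alistarh and J. H. Korhonen. Towards tight communication lower bounds for distributed optimisation. arXiv:2010.08222, 2020.

[2] Y. Arjevani and O. Shamir. Communication complexity of distributed convex learning and optimization. In *NeurIPS*, 2015.

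[3] A. Chakrabarti and O. Regev. An optimal lower bound on the communication complexity of gap-Hamming-distance. *SIAM Journal on Computing*, 41(5), 2012.

[4] Y. Dagan, G. Kur, and O. Shamir. Space lower bounds for linear prediction in the streaming model. In *COLT*, 2019.

[5] M. Ghadiri, Y. T. Lee, S. Padmanabhan, W. Swartworth, D. P. Woodruff, and G. Ye. Improving the bit complexity of communication for distributed convex optimization. In *STOC*, 2024. arXiv:2403.19146.

[6] U. Hadar, J. Liu, Y. Polyanskiy, and O. Shayevitz. Communication complexity of estimating correlations. In *STOC*, 2019.

[7] I. Kerenidis, S. Laplante, V. Lerays, J. Roland, and D. Xiao. Lower bounds on information complexity via zero-communication protocols and applications. In *FOCS*, 2012.

[8] J. D. Lee, Q. Lin, T. Ma, and T. Yang. Distributed stochastic variance reduced gradient methods by sampling extra data with replacement. *Journal of Machine Learning Research*, 18, 2017.

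[9] A. Nemirovski. On parallel complexity of nonsmooth convex optimization. *Journal of Complexity*, 10(4):451–463, 1994.

[10] N. Nisan and A. Wigderson. Rounds in communication complexity revisited. *SIAM Journal on Computing*, 22(1), 1993.

[11] J. M. Phillips, E. Verbin, and Q. Zhang. Lower bounds for number-in-hand multiparty communication complexity, made easy. In *SODA*, 2012.

[12] R. Raz. A parallel repetition theorem. *SIAM Journal on Computing*, 27(3), 1998.

[13] J. N. Tsitsiklis and Z.-Q. Luo. Communication complexity of convex optimization. *Journal of Complexity*, 3(3), 1987.

[14] S. S. Vempala, R. Wang, and D. P. Woodruff. The communication complexity of optimization. In *SODA*, 2020.

[15] Y. Zhang and L. Xiao. Communication-efficient distributed optimization of self-concordant empirical loss. arXiv:1501.00263, 2015.
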